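# Anderson localization and Poisson statistics for the white-noise Schrödinger operator in dimensions two and three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+\xi$ be the renormalized Schrödinger operator with white-noise potential on $\mathbb R^d$, $d\in\{2,3\}$. We prove that at low energies $H$ has pure point spectrum, exponentially decaying eigenfunctions and strong dynamical localization. In dimension three, localization was open at every energy. We also prove that the lowest eigenvalues in a large box have Poisson statistics, and that their eigenfunctions take the shape of the Gagliardo–Nirenberg optimizer. This proves the shape conjecture of Hsu and Labbé as stated, and their Poisson conjecture with the centring defined by a quantile. The main tool is Talagrand's transport inequality combined with a pathwise Cameron–Martin shift estimate, an idea taken from Bailleul, Hoshino and Takano.

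## 1. Introduction

Let $\xi$ be white noise on $\mathbb R^d$, $d\in\{2,3\}$. Let $\xi_\varepsilon$ be its convolution with an even, smooth, compactly supported mollifier at scale $\varepsilon$. For suitable diverging constants $c_\varepsilon$, the operators
$$H^\varepsilon=-\Delta+\xi_\varepsilon+c_\varepsilon$$
converge as $\varepsilon\to0$. Such constructions are given in [AC, GUZ, La, MZ, HL2]. We write $H$ for the limit on $\mathbb R^d$ and $H_U$ for the Dirichlet limit on a bounded open set $U$. The eigenvalues of $H_U$ are $\lambda_1(U)\le\lambda_2(U)\le\cdots$. These operators are canonical up to one additive constant, which we fix.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. Write $\|\cdot\|$ for the $L^2$ norm and for the operator norm, and put
$$\gamma=2-\tfrac d2,\qquad \rho=\tfrac12\|Q\|_{4}^4,\qquad \psi=Q/\|Q\|.$$

### Previous results

- For $d=1$, McKean [Mc] proved Gumbel fluctuations of the ground state energy. Dumaz and Labbé [DL1] obtained Poisson statistics and the shape of the eigenfunctions. For localization on the line, see [DL2] and its references.
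- For $d=2$, Ueki [U] proved pure point spectrum with exponentially decaying eigenfunctions at low energies.
- For $d=2,3$, Hsu and Labbé [HL2] constructed $H$ and proved that its spectrum is $\mathbb R$. To my knowledge nothing was known about the spectral type for $d=3$.
- On $\Lambda_L=(-L/2,L/2)^d$, the first-order asymptotics $\lambda_n(\Lambda_L)\sim-(d\rho^{-1}\log L)^{1/\gamma}$ are due to Chouk and van Zuijlen [CZ] for $d=2$ and to Hsu and Labbé [HL1] for $d=3$. The introduction of [HL1] conjectures Poisson statistics and the shape of the eigenfunctions and of the noise.
- Matsuda and van Zuijlen [MZ] constructed the integrated density of states and found its logarithmic tail.

For function-valued Gaussian potentials, low-energy localization is proved in [FLM], and Poisson statistics of the extreme eigenvalues on the lattice in [CLZ].

### Results

For $x\in\mathbb Z^d$, let $\chi_x$ be the indicator function of $x+[-\frac12,\frac12)^d$.

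**Theorem 1.** *Let $d\in\{2,3\}$ and $\eta,\zeta\in(0,1)$. There are $E_*<0$ and $c,C>0$ such that the following hold.*

*(a) Almost surely, the spectrum of $H$ in $(-\infty,E_*)$ is pure point, and every eigenfunction $u$ with eigenvalue $E<E_*$ satisfies*
$$\limsup_{|x|\to\infty}|x|^{-1}\log\|\chi_xu\|\le-(1-\eta)\sqrt{|E|}.$$

*(b) With the supremum taken over Borel functions $|f|\le 1_{(-\infty,E_*)}$,*
$$\mathbb E\sup_f\|\chi_xf(H)\chi_y\|\le Ce^{-c|x-y|^\zeta}\qquad(x,y\in\mathbb Z^d).$$

*Moreover, the integrated density of states is Lipschitz on every half-line $(-\infty,E]$, $E\in\mathbb R$.*

Let $p(t)=\mathbb P(\lambda_1((0,1)^d)<-t)$. We show below that $p$ is continuous and strictly decreasing. For large $L$, define $a_L$ and $b_L$ by
$$L^dp(a_L)=1,\qquad b_L=a_L^{1-\gamma}/(\rho\gamma).$$
Let $\varphi_{n,L}$ be real orthonormal eigenfunctions of $H_{\Lambda_L}$, extended by zero. Let $U_{n,L}$ be a maximum point of $|\varphi_{n,L}|$.

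**Theorem 2.** *Let $d\in\{2,3\}$ and $L\to\infty$. Then $a_L\sim(d\rho^{-1}\log L)^{1/\gamma}$, and the following hold.*

*(a) The sequence*
$$\Big(\frac{\lambda_n(\Lambda_L)+a_L}{b_L},\ \frac{U_{n,L}}L\Big)_{n\ge1}$$
*converges in finite-dimensional distributions to the points, ordered by first coordinate, of a Poisson process on $\mathbb R\times[-\frac12,\frac12]^d$ with intensity $e^s\,ds\,du$. In particular, $-(\lambda_1(\Lambda_L)+a_L)/b_L$ converges to the Gumbel law.*

*(b) For each $n$, in probability,*
$$a_L^{-d/4}|\varphi_{n,L}|\big(U_{n,L}+\cdot/\sqrt{a_L}\big)\to\psi\quad\text{in }L^2\cap L^\infty(\mathbb R^d),$$
$$a_L^{-1}\xi\big(U_{n,L}+\cdot/\sqrt{a_L}\big)\to-Q^2\quad\text{in }H^{-2}_{\rm loc}(\mathbb R^d).$$

**What is new.** The main new results are Theorem 1 for $d=3$ and Theorem 2 for both dimensions. For $d=2$, pure point spectrum and exponential decay are due to Ueki.

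Theorem 2(b) is the second conjecture of [HL1], in a stronger topology. It is unaffected if $a_L$ is replaced by an asymptotically equivalent sequence.

Theorem 2(a) is their first conjecture with one difference. They centre at the solution of $L^da^{d/2}e^{-\rho a^\gamma}=1$. This is asymptotically equivalent to our $a_L$, but I do not claim that the two agree to precision $b_L$. For $d=2$, no centring that ignores the additive constant in $H$ can work for all normalizations, because $b_L$ is then constant.

### Method

Bailleul, Hoshino and Takano [BHT] control the renormalized model of $\omega+h$ for a typical noise $\omega$ and *all* Cameron–Martin shifts $h$ at once. This allows them to take for $h$ the random displacement supplied by a transport inequality.

We apply this mechanism to white noise conditioned on a spectral event. The conditioned operator becomes a typical white-noise operator plus an $L^2$ potential of controlled norm. A crude form of this statement gives the tail and moment estimates needed for multiscale analysis. A sharp form gives the shape of a deep well. Poisson statistics then follow with the help of Ehrhard's inequality and the van den Berg–Kesten–Reimer inequality.

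## 2. Cited results

We realize $\mathbb P$ on a separable Banach space $\Omega$ continuously embedded in $\mathcal C^{-7/4}_{\rm loc}$. Its Cameron–Martin space is $L^2(\mathbb R^d)$.

**Fact A** (exponential transform [MZ]; see also [GUZ]). *There are constants $c_\varepsilon$, an exponent $\alpha_0\in(0,1)$, a sequence $\varepsilon\to0$ and a Borel set $\Omega_0$ of full measure with the following property. For every ball $B$ and $\omega\in\Omega_0$ there are smooth real functions $W^\varepsilon$, measurable in $\omega$, such that on a neighbourhood of $\overline B$*
$$W^\varepsilon\to W\ \text{ in }\mathcal C^{\alpha_0},\qquad Y^\varepsilon:=e^{2W^\varepsilon}\big(\omega_\varepsilon+c_\varepsilon-\Delta W^\varepsilon-|\nabla W^\varepsilon|^2\big)\to Y\ \text{ in }\mathcal C^{-1+\alpha_0}.$$

This is the qualitative content of the "construction assumption" of [MZ], which holds for white noise in $d=2,3$. From now on $\varepsilon$ runs along this sequence or a subsequence.

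**Fact B** [HL2, Theorem 1]. *On $\mathbb R^d$, the renormalized operators converge in probability, in the strong resolvent sense, to a self-adjoint operator $H$.*

The remark after Lemma 4 shows that the same constants can be used in Facts A and B.

**Fact C** (Talagrand's inequality [T, FU]). *If $\mathbb P(A)>0$, there is a pair $(\xi,h)$ with $\xi\sim\mathbb P$, $\ \xi+h\sim\mathbb P(\cdot\,|A)$ and $\mathbb E\|h\|^2\le2\log(1/\mathbb P(A))$.*

**Fact D** [Li, K]. *Put $\|v\|_{H^1}^2=\|\nabla v\|^2+\|v\|^2$. The infimum of $\|v\|_{H^1}^2$ over real $v\in H^1(\mathbb R^d)$ with $\|v\|_4=1$ is $\varkappa:=\|Q\|_4^2=\sqrt{2\rho}$. Every minimizing sequence approaches the set $\{\pm Q(\cdot-y)/\|Q\|_4:y\in\mathbb R^d\}$ in $H^1$.*

Other classical results are stated where they are used.

## 3. Shifts and a priori estimates

### 3.1 The pathwise shift estimate

Multiply $Y^\varepsilon$ by a cutoff and apply $(1-\Delta)^{-1}$. This gives $Y^\varepsilon=F_0^\varepsilon-\operatorname{div}F^\varepsilon$ on $B$, where $F^\varepsilon$ and $F_0^\varepsilon$ converge uniformly to bounded limits $F$ and $F_0$. We call $(W,F,F_0)$ a *triple* for $\omega$.

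For open $U\subset B$, set $\mathcal D(U)=e^WH_0^1(U)$ and $\tilde u=e^{-W}u$. Define
$$q_\omega(v,u)=\int e^{2W}\nabla\overline{\tilde v}\cdot\nabla\tilde u+F\cdot\nabla(\overline{\tilde v}\tilde u)+F_0\overline{\tilde v}\tilde u,\qquad q_\omega(u)=q_\omega(u,u).\tag{1}$$

**Lemma 1.** *Let $\omega\in\Omega_0$. For every real $h\in L^2$, the operators $H_U^\varepsilon(\omega+h)$ converge in the norm resolvent sense. The limit $H_U(\omega+h)$ has compact resolvent and is associated with the closed form*
$$q_{\omega+h}(u)=q_\omega(u)+\int h|u|^2,\qquad u\in\mathcal D(U).$$
*With constants depending only on the sup norms of the triple,*
$$q_{\omega+h}(u)\ge c\|\nabla\tilde u\|^2-C(1+\|h\|)^{2/\gamma}\|\tilde u\|^2.\tag{2}$$

*Proof.* The Gagliardo–Nirenberg inequality gives $\int|h||\tilde u|^2\le C\|h\|\,\|\nabla\tilde u\|^{d/2}\|\tilde u\|^{\gamma}$. Young's inequality then gives (2).

By integration by parts, the form of $H^\varepsilon_U(\omega+h)$ evaluated at $e^{W^\varepsilon}v$ equals
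$$\int e^{2W^\varepsilon}|\nabla v|^2+F^\varepsilon\cdot\nabla|v|^2+\big(F_0^\varepsilon+e^{2W^\varepsilon}h_\varepsilon\big)|v|^2.$$
Since $h_\varepsilon\to h$ in $L^2$, these forms converge in norm on $H_0^1(U)$. Adding $K\int e^{2W^\varepsilon}|v|^2$, with $K$ large, makes them uniformly coercive. The corresponding operators $A^\varepsilon:H_0^1\to H^{-1}$ therefore have norm convergent inverses. Finally,
$$(H_U^\varepsilon+K)^{-1}=e^{W^\varepsilon}(A^\varepsilon)^{-1}e^{W^\varepsilon}.\qquad\square$$

The limit does not depend on the triple. So the forms on different domains are consistent, and we denote them all by $q$. In particular, $\lambda_n(U)$ decreases as $U$ grows.

The operator $H_U$ depends only on the noise in an arbitrarily small neighbourhood of $U$. If $|\partial U|=0$, the Wiener chaos expansion shows that, up to null sets, it depends only on the noise in $U$. Disjoint sets of this kind thus give independent operators.

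For real Lipschitz $\theta$, the product rule in (1) gives
$$q(\theta u)=\operatorname{Re}q(\theta^2u,u)+\|u\nabla\theta\|^2.\tag{3}$$
If $\sum_j\theta_j^2=1$, summation gives the IMS formula
$$q(u)=\sum_jq(\theta_ju)-\sum_j\|u\nabla\theta_j\|^2.\tag{4}$$

Fix smooth functions $\theta_k=\theta_0(\cdot-k)$, $k\in\mathbb Z^d$, compactly supported in $D_k=k+(-1,1)^d$, with $\sum\theta_k^2=1$ and $\sum|\nabla\theta_k|^2\le C_0$. Let $n(U)$ be the number of cubes $D_k$ that meet $U$.

**Lemma 2.** *There is $M$ such that, for each $k$, almost surely $\xi=\omega+h$, where $\omega$ has a triple on $D_k$ with*
$$\|W\|_{\mathcal C^{\alpha_0}}+\|F\|_\infty+\|F_0\|_\infty\le M,$$
*and $\|h\|=r_k$ satisfies $\mathbb P(r_k>s)\le e^{-s^2/4}$. Consequently, $\operatorname{tr}(E-H_{D_k})_+$ has moments of all orders for each $E$, and*
$$\mathbb P(\lambda_1(U)<-t)\le Cn(U)e^{-ct^\gamma}\qquad(t\ge0).\tag{5}$$

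*Proof.* By stationarity, take $k=0$. Choose $M$ and a compact set $G\subset\Omega_0$, with $\mathbb P(G)\ge\frac12$, on which the bound on the triple holds. Let $r_0=\inf\{\|h\|:\xi-h\in G\}$. Closed Cameron–Martin balls are compact in $\Omega$, so $r_0$ is measurable and the infimum is attained when finite.

We use Marton's argument [Ma]. Apply Fact C to $A=\{r_0>s\}$. On $\{\xi\in G\}$ we have $\|h\|>s$. Hence $s^2/2\le2\log(1/\mathbb P(A))$, which is the tail bound.

By (2) and the min–max principle,
$$\lambda_j(D_0)\ge cj^{2/d}-C(1+r_0)^{2/\gamma}.$$
This gives the moments. It also gives (5), because (4) implies $\lambda_1(U)\ge\min\lambda_1(D_k)-C_0$, with the minimum over the cubes meeting $U$. $\square$

### 3.2 A commutator estimate

Functions in $\mathcal D(U)$ need not lie in $H^1$, so the usual bound on $[H,\theta]$ is not available. We replace it by a bound that involves only the ground state energy. Put
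$$J_\theta(v,u)=q(v,\theta u)-q(\theta v,u)=\int e^{2W}\nabla\theta\cdot\big(\tilde u\nabla\overline{\tilde v}-\overline{\tilde v}\nabla\tilde u\big).$$
Call $u$ a *$z$-solution* in an open set $S$ if $q(w,u)=z\langle w,u\rangle$ for all $w\in\mathcal D(S)$. Write $\lambda_-=\max(-\lambda,0)$.

**Lemma 3.** *Let $S\subset B\subset U$ be bounded open sets. Let $\theta,\vartheta$ be real Lipschitz functions, where $0\le\vartheta\le1$, $\vartheta$ has compact support in $S$, and $\vartheta=1$ wherever $\nabla\theta\ne0$. Suppose $u,v\in\mathcal D(U)$ are $z$- and $z'$-solutions in $S$, with $\operatorname{Re}z,\operatorname{Re}z'\le0$. Then, with a universal constant $C$,*
$$|J_\theta(v,u)|\le C\|\nabla\theta\|_\infty\big(\lambda_1(B)_-+\|\nabla\vartheta\|_\infty^2\big)^{1/2}\|1_Su\|\,\|1_Sv\|.$$
*The same holds for smooth potentials.*

*Proof.* The form $q_+=q+\lambda_1(B)_-\|\cdot\|^2$ is nonnegative on $\mathcal D(B)$. Let $u_0,v_0\in\mathcal D(B)$ be real and put $w=u_0+iv_0$. For all $s\in\mathbb R$,
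$$0\le q_+(e^{is\theta}w)=q_+(w)+2sJ_\theta(v_0,u_0)+s^2\|w\nabla\theta\|^2.$$
Therefore
$$J_\theta(v_0,u_0)^2\le\|\nabla\theta\|_\infty^2\big(q_+(u_0)+q_+(v_0)\big)\big(\|u_0\|^2+\|v_0\|^2\big).$$

Normalize $\|1_Su\|=\|1_Sv\|=1$. By (3), both $q_+(\vartheta u)$ and $q_+(\vartheta v)$ are at most $\lambda_1(B)_-+\|\nabla\vartheta\|_\infty^2$. Also $J_\theta(v,u)=J_\theta(\vartheta v,\vartheta u)$. Apply the last display to the real and imaginary parts of $\vartheta u$ and $\vartheta v$. Smooth potentials are the case $W=0$, $F=0$. $\square$

Write $B_R(x)$ for the open Euclidean ball, and $B_R=B_R(0)$.

**Lemma 4.** *Almost surely, $f(H_{B_R})1_{B_R}\to f(H)$ strongly as $R\to\infty$ in $\mathbb N$, for all $f\in C_0(\mathbb R)$. If $Hu=Eu$ and $\theta\in C_c^\infty$ equals one on a ball $B$, then $\theta u\in\mathcal D(U)$ for some bounded $U$, and $\theta u$ is an $E$-solution in $B$.*

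*Proof.* Let $f_1,f_2\in L^2$ be supported in $B_{R/4}$. Put $u=(H^\varepsilon-i)^{-1}f_1$ and $v=(H^\varepsilon_{B_R}+i)^{-1}f_2$. Take $\theta\in C_c^\infty(B_{3R/4})$ equal to one on $B_{R/2}$, with $|\nabla\theta|\le C/R$. The two equations give $\langle f_2,u\rangle-\langle v,f_1\rangle=J_\theta(v,u)$. Lemma 3 in the annulus $B_R\setminus\overline{B_{R/4}}$ yields
$$\big|\big\langle f_2,[(H^\varepsilon-i)^{-1}-(H^\varepsilon_{B_R}-i)^{-1}]f_1\big\rangle\big|\le\frac CR\big(1+\lambda_1^\varepsilon(B_R)_-\big)^{1/2}\|f_1\|\|f_2\|.\tag{6}$$

Let $\varepsilon\to0$ along a subsequence on which Fact B holds almost surely. By (5) and Borel–Cantelli, $\lambda_1(B_R)_-\le R$ for large $R$. Thus $T_R=(H_{B_R}-i)^{-1}1_{B_R}$ converges weakly to $(H-i)^{-1}$. The convergence is strong, because $\|T_Rf_1\|^2=\operatorname{Im}\langle f_1,T_Rf_1\rangle$. Complex conjugation and the Stone–Weierstrass theorem give the first claim.

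For an eigenfunction $u$, put $u_R=T_R(H-i)u$. Then $u_R\to u$ and $H_{B_R}u_R\to Eu$ in $L^2$. By (3), $\theta u_R$ is Cauchy in the form norm. Passing to the limit in the weak equation for $u_R$ gives the second claim. $\square$

*Remark.* With $iy$ in place of $i$, the right side of (6) gains a factor $y^{-2}$. It follows that the spectral measures of $H^\varepsilon$ at $f_1$ are tight when the constants of Fact A are used. Any constants for which Fact B holds therefore differ from these by a bounded sequence. Along a subsequence the difference converges, and it only adds a constant to $H$.

## 4. Local traces and the Wegner estimate

Let $\varphi_j$ be orthonormal eigenfunctions of $H_U$, and put
$$N_x(U)=\sum_{\lambda_j(U)\le1}\|\chi_x\varphi_j\|^2.$$

**Lemma 5.** *We have $\sup_{x,U}\mathbb E\,N_x(U)^2<\infty$. For each $E\in\mathbb R$ there is $C_E$ such that*
$$\mathbb E\operatorname{tr}1_I(H_U)\le C_E\,n(U)\,|I|\qquad\text{for all intervals }I\subset(-\infty,E].\tag{7}$$

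*Proof.* Put $E'=E+C_0+1$ and $A_k=(E'-H_{D_k})_+$. Then
$$q(\theta_ku)\ge E'\|\theta_ku\|^2-\langle\theta_ku,A_k\theta_ku\rangle.$$
Together with (4), this gives
$$q(u)\le E\|u\|^2\quad\Longrightarrow\quad\|u\|^2\le\sum_k\langle\theta_ku,A_k\theta_ku\rangle.\tag{8}$$

Let $w=e^{-|\cdot-x|}$. If $\lambda_j(U)\le1$, then (3) gives $q(w\varphi_j)\le2\|w\varphi_j\|^2$. Apply (8) with $E=2$ and sum over $j$:
$$N_x(U)\le C\sum_ke^{-2|k-x|}\operatorname{tr}A_k.$$
Lemma 2 now gives the first claim.

Next, let $e_{k,j}$ be orthonormal eigenfunctions of $H_{D_k}$, and put $f_{k,j}=1_U\theta_ke_{k,j}$. Summing (8) over the eigenfunctions of $H_U$ with eigenvalue in $I$ gives
$$\operatorname{tr}1_I(H_U)\le\sum_{k,j}(E'-\lambda_j(D_k))_+\langle f_{k,j},1_I(H_U)f_{k,j}\rangle.\tag{9}$$

Fix $k$. As for smooth Gaussian potentials [FLM], write $\xi=\xi^\perp+s1_{D_k}$, where $s\sim N(0,2^{-d})$ is independent of $\xi^\perp$. Let $\nu$ be the density of $s$. By Lemma 1,
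$$H_U=H_U(\xi^\perp)+s1_{D_k},\qquad \lambda_j(D_k)=\lambda_j^\perp+s,$$
and the $e_{k,j}$ can be chosen to depend on $\xi^\perp$ only.

We use two inequalities. The first is spectral averaging [CH]: for a self-adjoint $A$, an orthogonal projection $P$ and $f=Pf$,
$$\int_{\mathbb R}\langle f,1_I(A+sP)f\rangle\,ds\le|I|\,\|f\|^2.$$
The second is
$$\sup_s\nu(s)(y-s)_+\le C\int\nu(s')(y+1-s')_+\,ds'\qquad(y\in\mathbb R).$$
To see it, integrate over the unit interval that starts at $s$ and points towards the origin.

By these inequalities, the $k$-th term of (9) has expectation at most $C|I|\,\mathbb E\operatorname{tr}(E'+1-H_{D_k})_+$. Only $n(U)$ terms are nonzero, so (7) follows. $\square$

At its continuity points, the integrated density of states is the almost sure limit of $L^{-d}\operatorname{tr}1_{(-\infty,E]}(H_{\Lambda_L})$ [MZ]. Its Lipschitz continuity follows from (7) and Fatou's lemma.

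## 5. Proof of Theorem 1

We use multiscale analysis [FS, DK, GK]. We first work at a fixed energy and then pass to all energies, as in [ETV, Ch]. Fix $\zeta\in(0,1)$ and $\eta\in(0,\frac14)$. We prove the theorem with $2\eta$ in place of $\eta$.

### 5.1 Two deterministic bounds

Let $L\ge3$, $x\in\mathbb Z^d$ and $E\le0$. Put
$$B=B_L(x),\qquad S=\{L-1<|\cdot-x|<L\},\qquad G=(H_B-E)^{-1}.$$
Let $u$ be an $E$-solution in $B$ and let $A\subset B_{L-1}(x)$. Take a cutoff $\theta$ that passes from one to zero in the middle third of $S$. For $f$ supported in $A$ we have $\langle f,u\rangle=J_\theta(Gf,u)$. Lemma 3 gives
$$\|1_Au\|\le C(1+\lambda_1(B)_-)^{1/2}\|1_AG1_S\|\,\|1_Su\|.\tag{10}$$

With a sufficiently large constant $C_*$, define
$$g_L(x,E)=C_*L^d(1+\lambda_1(B)_-)^{1/2}\|\chi_xG1_S\|,$$
and set $g_L(x,E)=\infty$ if $E\in\sigma(H_B)$. Then (10) implies
$$\|\chi_xu\|\le g_L(x,E)\max_{|y-x|\le L+1}\|\chi_yu\|.\tag{11}$$

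Below the spectrum we have the Agmon bound
$$\mu\ge0,\quad E+\mu^2+1\le\lambda_1(B)\quad\Longrightarrow\quad\|\chi_xG1_S\|\le e^{-\mu(L-2)}.\tag{12}$$
Indeed, take $u=G1_Sf$ and $w=e^{-\mu|\cdot-x|}$. Then (3) gives $\|wu\|\le\|w1_Sf\|$, which implies (12).

### 5.2 Fixed energy

Put $m(E)=(1-\eta)\sqrt{|E|}$ and $m'(E)=(1-2\eta)\sqrt{|E|}$.

**Proposition 6.** *There are $E_0\le-4$ and $L_1$ such that, for all $E\le E_0$, $L\ge L_1$ and $x\in\mathbb Z^d$,*
$$\mathbb P\big(g_L(x,E)>e^{-m(E)L}\big)\le e^{-L^\zeta}.$$

*Proof.* Let $\mathsf P(\ell,m)$ be the statement $\mathbb P(g_\ell(0,E)>e^{-m\ell})\le e^{-\ell^\zeta}$. Choose $\alpha>1$ with $\alpha^2\zeta<1$. We claim that there is $\tau>0$ such that, for $\ell$ large, uniformly in $E\le0$ and $m\ge1$,
$$\mathsf P(\ell,m)\quad\Longrightarrow\quad\mathsf P\big(L,m(1-\ell^{-\tau})\big)\qquad\text{for all }L\in[\ell^\alpha,\ell^{\alpha^2}].\tag{13}$$

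Put
$$n=\Big\lfloor\frac{L-1}{\ell+4}\Big\rfloor,\qquad r_j=3+j(\ell+4),\qquad J=\lceil4(L/\ell)^\zeta\rceil.$$
Call $j\in\{0,\dots,n-1\}$ *good* if $g_\ell(y,E)\le e^{-m\ell}$ for all lattice points with $r_j-2\le|y|\le r_j+1$. Otherwise call it *bad*. All these balls $B_\ell(y)$ lie in $B_{L-1}$.

Distinct indices of equal parity involve disjoint annuli, so they give independent events. The probability of at least $2J$ bad indices is therefore at most
$$2\big(CnL^de^{-\ell^\zeta}\big)^J\le2e^{-2L^\zeta}.$$
By (5) and (7), the following then hold with probability at least $1-e^{-L^\zeta}$:

- fewer than $2J$ indices are bad;
- $\lambda_1(B_L)\ge-L^2$;
- $\operatorname{dist}(E,\sigma(H_{B_r}))\ge e^{-2L^\zeta}$ for $r\in\{r_0,\dots,r_{n-1},L\}$.

Work on this event. Let $u=(H_{B_L}-E)^{-1}1_Sf$ with $\|f\|=1$. This is an $E$-solution in $B_{L-1}$. Put
$$M(r)=\max_{|y|\le r}\|\chi_yu\|,\qquad \Gamma=e^{3L^\zeta}.$$
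For a good index $j$, apply (10) in $B_{r_j}$ and then (11) at scale $\ell$:
$$M(r_j-2)\le\Gamma\max_{r_j-2\le|y|\le r_j+1}\|\chi_yu\|\le\Gamma e^{-m\ell}M(r_{j+1}-2).$$
Use this for $n-2J$ good indices, and use the monotonicity of $M$ for the others. Since $\|u\|\le e^{2L^\zeta}$, we obtain
$$g_L(0,E)\le\Gamma^{n+1}e^{-m\ell(n-2J)}.$$
As $m\ge1$, the logarithm of the right side is at most
$$-mL\Big(1-\frac C\ell-C(\ell/L)^{1-\zeta}-\frac{CL^\zeta}{\ell}\Big).$$
This proves (13).

Choose $L_0\ge8/\eta$ so large that (13) holds for $\ell\ge L_0$ and $\prod_{k\ge0}(1-L_0^{-\tau\alpha^k})\ge1-\eta/2$. Choose $K$ with $\mathbb P(\lambda_1(B_{L_0})<-K)\le e^{-L_0^\zeta}$. By (12) with $\mu^2=|E|-K-1$, the statement $\mathsf P(L_0,(1-\eta/2)\sqrt{|E|})$ holds for all sufficiently negative $E$. Iterating (13) proves the proposition with $L_1=L_0^\alpha$. $\square$

### 5.3 All energies at once

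Put $E_*=E_0-1$.

**Proposition 7.** *For $L$ large and $|x-y|\ge2L$, with probability at least $1-e^{-L^\zeta/4}$,*
$$\min\{g_L(x,E),g_L(y,E)\}\le e^{-m'(E)L}\qquad\text{for all }E\le E_*.\tag{14}$$

*Proof.* Let $\delta=e^{-L^\zeta/3}$ and
$$\Sigma_x=\{E\in[-L^4-1,E_0]:g_L(x,E)>e^{-m(E)L}\}.$$
Consider three conditions.

1. $|\Sigma_x|,|\Sigma_y|\le\delta^2$. By Proposition 6, Fubini's theorem and Markov's inequality, this fails with probability at most $CL^4\delta$.
2. Both balls have ground state energy at least $-L^2$. By (5), this fails with probability at most $CL^de^{-cL}$.
3. No $E\le0$ is within $2\delta$ of the spectra of both balls. By independence and both parts of Lemma 5, this fails with probability at most $CL^{2d}\delta$.

Assume all three. For $E<-L^4$, (14) follows from (12) with $\mu^2=|E|-L^2-1$.

Now let $E\in[-L^4,E_*]$ and $m=m(E)$. We may assume that $\operatorname{dist}(E,\sigma(H_B))\ge2\delta$ for $B=B_L(x)$. For unit vectors $f_1,f_2$, the function
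$$\mathcal F(z)=C_*L^d(1+\lambda_1(B)_-)^{1/2}\langle f_1,\chi_x(H_B-E-z)^{-1}1_Sf_2\rangle$$
is analytic on $|z|\le\delta$ and bounded there by $\delta^{-2}$.

Let $P$ be its Taylor polynomial of degree $N=\lceil3mL^{1-\zeta}\rceil+1$. On $I=[-\delta^2,\delta^2]$, Cauchy's estimates give
$$|\mathcal F-P|\le2\delta^{N-1}\le2e^{-mL}.$$
By condition 1, $|\mathcal F|\le2e^{-mL}$ on a set $A\subset I$ with $|A|\ge|I|/2$.

Remez's inequality states that $\sup_I|P|\le(4|I|/|A|)^N\sup_A|P|$ for polynomials of degree at most $N$. Hence
$$|\mathcal F(0)|=|P(0)|\le4\cdot8^Ne^{-mL}\le e^{-m'(E)L}$$
for $L$ large, uniformly in $E$. Taking the supremum over $f_1,f_2$ proves (14). $\square$

### 5.4 Conclusion

**Dynamical localization.** We may assume that $L=|x-y|/2$ is large. Let $B_R$ contain $B_L(x)\cup B_L(y)$. In terms of the eigenfunctions of $H_{B_R}$, put
$$\mathcal Q_R=\sum_{\lambda_j(B_R)\le E_*}\|\chi_x\varphi_j\|\,\|\chi_y\varphi_j\|.$$
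Write $N_z=N_z(B_R)$. Always $\mathcal Q_R\le(N_xN_y)^{1/2}$. On the event (14), the bound (11) and $m'\ge1$ give
$$\mathcal Q_R\le e^{-L}\sum_{|z-x|\le L+1}(N_zN_y)^{1/2}+e^{-L}\sum_{|z-y|\le L+1}(N_xN_z)^{1/2}.$$
Lemma 5 and the Cauchy–Schwarz inequality yield
$$\mathbb E\mathcal Q_R\le CL^de^{-L}+Ce^{-L^\zeta/8}.$$

For $f\in C_c((-\infty,E_*))$ with $|f|\le1$, Lemma 4 gives $\|\chi_xf(H)\chi_y\|\le\liminf_R\mathcal Q_R$. Such functions determine the total variation of a complex measure on $(-\infty,E_*)$. The bound therefore extends to all Borel $|f|\le1_{(-\infty,E_*)}$. Fatou's lemma proves (b).

**Pure point spectrum.** Let $P=1_{(-\infty,E_*)}(H)$, and let $P_c$ be the projection onto the continuous subspace. By Lemmas 4 and 5, almost surely
$$\|\chi_xP\|_{\rm HS}^2\le\liminf_RN_x(B_R)<\infty.$$
So $1_{B_R}P$ is compact. For a compactly supported unit vector $f$,
$$\|P_cPf\|^2\le\|1_{B_R}e^{-itH}P_cPf\|+\sup_s\|1_{B_R^c}e^{-isH}Pf\|.$$
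By the RAGE theorem, the time average of the first term tends to zero. By (b), almost surely the second term tends to zero as $R\to\infty$, for every such $f$. Hence $P_cP=0$.

**Decay.** By Borel–Cantelli, almost surely the following holds for every $x_0\in\mathbb Z^d$ and all large integers $L$: the pair $(x_0,y)$ satisfies (14) whenever $2L\le|y-x_0|\le L^2$.

Let $u$ be a normalized eigenfunction with eigenvalue $E<E_*$, and choose $x_0$ with $\chi_{x_0}u\ne0$. By Lemma 4, (11) applies to $u$. It forces $g_L(x_0,E)>e^{-m'(E)L}$ for large $L$. Consequently
$$g_L(y,E)\le e^{-m'(E)L}\qquad\text{for }2L\le|y-x_0|\le L^2.$$

For $R=|y-x_0|$ large, take $L=\lceil R^{2/3}\rceil$. Starting at $y$, we can apply (11) at least $\lfloor(R-2L)/(L+1)\rfloor$ times without leaving this annulus. Thus $\|\chi_yu\|\le e^{-(1-o(1))m'(E)R}$. This completes the proof of Theorem 1. $\square$

## 6. A single deep well

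In this section $B$ is a fixed open cube and $p_B(t)=\mathbb P(\lambda_1(B)<-t)$.

### 6.1 Its shape

Fix a metric $\operatorname{dist}$ for $H^{-2}_{\rm loc}$, and define
$$\Delta_t(B)=\inf_{z,\varphi}\Big\{\big\|t^{-d/4}\varphi(z+\cdot/\sqrt t)-\psi\big\|+\operatorname{dist}\big(t^{-1}\xi(z+\cdot/\sqrt t),-Q^2\big)\Big\}.$$
The infimum is over $z\in B$ and real normalized ground states $\varphi$ of $H_B$.

**Proposition 8.** *As $t\to\infty$, we have $\log p_B(t)\sim-\rho t^\gamma$, and*
$$\mathbb P\big(\Delta_t(B)>\eta\ \big|\ \lambda_1(B)<-t\big)\to0\qquad\text{for every }\eta>0.$$

The logarithmic asymptotics are known [HL1]. We need the following proof of them because it also yields the second statement.

*Proof.* Assume $0\in B$. Write $W=W'+W''$, with $W''$ smooth and $\|W'\|_\infty$ as small as we wish. Substituting $\tilde u=e^{-W''}v$ in (1) gives a form of the same type with $W'$ in place of $W$. Hence, for each $\eta>0$, there are a random $W_\eta$ with $|W_\eta|\le\eta$ and a finite random variable $K_\eta$ such that $\mathcal D(B)=e^{W_\eta}H_0^1(B)$ and
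$$\big|q_\xi(e^{W_\eta}v)-\|\nabla v\|^2\big|\le\eta\|\nabla v\|^2+K_\eta\|v\|^2.$$

Let $\eta=\eta_t\to0$ so slowly that $K_{\eta_t}/t\to0$ in probability. Rescale by
$$u=e^{W_{\eta_t}}t^{d/4}v(\sqrt t\,\cdot),\qquad h=t\,k(\sqrt t\,\cdot),\qquad\text{so that}\quad\|h\|^2=t^\gamma\|k\|^2.$$
Lemma 1 gives, for real $v\in H^1_0(\sqrt tB)$,
$$t^{-1}q_{\xi+h}(u)=\|\nabla v\|^2+\int w_tkv^2+o(1)\|v\|_{H^1}^2,\qquad\|u\|^2=\int w_tv^2.\tag{15}$$
Here $w_t\to1$ uniformly. The term $o(1)$ tends to zero in probability, *uniformly in $v$ and $k$*.

*Lower bound.* Let $\varkappa'>\varkappa$. Choose $v\in C_c^\infty$ with $\|v\|_{H^1}^2<\varkappa'\|v\|_4^2$, and put $k=-\varkappa'v^2/\|v\|_4^2$. Then $\|k\|=\varkappa'$. By (15), the event $A=\{\lambda_1(B)<-t\}$ satisfies $\mathbb P(\xi+h\in A)\to1$. The Cameron–Martin theorem and the entropy inequality give
$$\mathbb P(\xi+h\in A)\log\frac1{\mathbb P(A)}\le\tfrac12\|h\|^2+\log2.$$
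Letting $\varkappa'\downarrow\varkappa$, we get
$$\limsup_{t\to\infty}\,2t^{-\gamma}\log(1/p_B(t))\le\varkappa^2.\tag{16}$$

*Upper bound.* Take the coupling $(\xi,h)$ of Fact C for $A$. Then
$$\mathbb E\|k\|^2\le2t^{-\gamma}\log(1/p_B(t)).\tag{17}$$
Although $h$ is random, (15) applies. Let $u$ be a real normalized ground state of $H_B(\xi+h)$. Then $\|v\|\to1$. Since the eigenvalue is below $-t$, (15) and Fact D give
$$(1-o(1))\|v\|_{H^1}^2\le\int k_-v^2\le\|k\|\,\|v\|_4^2\le\frac{\|k\|}{\varkappa}\|v\|_{H^1}^2.\tag{18}$$
Thus $\|k\|\ge\varkappa-o(1)$ in probability. Together with (16) and (17), this proves the asymptotics of $\log p_B$. It also shows that $\|k\|\to\varkappa$ in probability.

*Shape.* Every inequality in (18) is now asymptotically an equality. By Fact D and $\|v\|\to1$, there is a random $y$ such that, after changing the sign of $v$ if necessary,
$$\|v-\psi(\cdot-y)\|_{H^1}\to0\quad\text{in probability}.$$
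Since $v$ vanishes outside $\sqrt tB$, the point $z=y/\sqrt t$ lies in $B$ with probability tending to one.

The unit vector $e=v^2/\|v\|_4^2$ satisfies $\langle k_-,e\rangle\to\varkappa$. Since $\|k\|\to\varkappa$, it follows that $\|k+\varkappa e\|\to0$. Hence $\|k+Q^2(\cdot-y)\|\to0$.

Finally, $\xi\in\mathcal C^{-7/4}_{\rm loc}$. So the local $\mathcal C^{-7/4}$ norms of $t^{-1}\xi(z+\cdot/\sqrt t)$ are $O(t^{-1/8})$ in probability, uniformly in $z\in B$. Therefore $\Delta_t(B)$, evaluated at $\xi+h$, tends to zero in probability. $\square$

### 6.2 Its depth

Put $\beta(t)=t^{1-\gamma}/(\rho\gamma)$.

**Proposition 9.** *The function $p_B$ is continuous and strictly decreasing. For each $s\in\mathbb R$,*
$$p_B(t-s\beta(t))/p_B(t)\to e^s\qquad(t\to\infty).$$

*Proof.* As in Lemma 5, $\lambda_1(B)$ is the sum of a nondegenerate Gaussian variable and an independent variable. This proves the first claim.

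Let $\Phi$ be the standard normal distribution function. Ehrhard's inequality [E] implies that $t\mapsto\Phi^{-1}(\mathbb P(X\le t))$ is concave whenever $X$ is a continuous convex function of a Gaussian vector; see also [PV]. The variable $-\lambda_1^\varepsilon(B)$ is such a function of $\xi$, being a supremum of affine functions. Letting $\varepsilon\to0$, we find that
$$\Psi(t)=\Phi^{-1}(1-p_B(t))$$
is concave.

By Proposition 8, $\Psi(t)\sim\sqrt{2\rho}\,t^{\gamma/2}$. Fix $\delta>0$. By concavity, every slope of $\Psi$ within distance $o(t)$ of $t$ lies between the slopes of the chords over $[(1-2\delta)t,(1-\delta)t]$ and $[(1+\delta)t,(1+2\delta)t]$. Letting $\delta\to0$ shows that these slopes equal $(1+o(1))\gamma\Psi(t)/(2t)$. Since $\beta(t)=o(t)$,
$$\Psi(t)\big(\Psi(t)-\Psi(t-s\beta(t))\big)\to s.$$
The claim follows from $1-\Phi(x)\sim e^{-x^2/2}/(x\sqrt{2\pi})$. $\square$

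### 6.3 A second eigenvalue

**Proposition 10.** *For every $t\in\mathbb R$, $\ \mathbb P(\lambda_2(B)<-t)\le p_B(t)^2$.*

*Proof.* Suppose $\lambda_2(B)<-t$, and let $\varphi_1,\varphi_2$ be the first two real eigenfunctions. We first find a real $u\in\mathcal D(B)$ such that
$$q(u_\pm)<-t\|u_\pm\|^2.\tag{19}$$
If one of the two eigenfunctions changes sign, take it as $u$. Then (19) follows from the eigenvalue equation, because (1) gives $q(u_+,u_-)=0$. Otherwise we may assume that both are nonnegative. Orthogonality then gives $\varphi_1\varphi_2=0$, and we take $u=\varphi_1-\varphi_2$.

Approximate $\tilde u$ in $H^1$ by $v\in C_c^\infty(B)$. For a close approximation and small $\delta>0$, the two functions $e^W(v_\pm-\delta)_+$ still satisfy the strict inequality in (19). They have disjoint compact supports.

Partition $B$ into dyadic cubes of a given generation. For a family $I$ of these cubes, let $U_I$ be the interior of the union of their closures. Put $A_I=\{\lambda_1(U_I)<-t\}$. We have shown that $\{\lambda_2(B)<-t\}$ is contained in the increasing union, over generations, of the events
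$$\bigcup_{I\cap I'=\emptyset}A_I\cap A_{I'}.$$

The noises in the dyadic cubes are independent, and $A_I$ depends only on those indexed by $I$. In this situation the van den Berg–Kesten–Reimer inequality [R] gives
$$\mathbb P\Big(\bigcup_{I\cap I'=\emptyset}A_I\cap A_{I'}\Big)\le\mathbb P\Big(\bigcup_IA_I\Big)^2.$$
Reimer's theorem concerns finite product spaces. To apply it, approximate each of the finitely many $A_I$ by an event that depends on finite partitions of the coordinates in $I$.

Since $A_I\subset\{\lambda_1(B)<-t\}$ for every $I$, the proposition follows. $\square$

## 7. Proof of Theorem 2

We write "whp" for "with probability tending to one as $L\to\infty$". A *lattice cube* is an open cube with axis-parallel sides and corners in $\mathbb Z^d$. Write $p_r$ for $p_B$ when $B$ has side $r$.

The asymptotics of $a_L$ follow from Proposition 8. Since $\gamma\le1$, the sequence $b_L$ is bounded below. Fix $s\in\mathbb R$ and put
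$$t=a_L-sb_L\sim a_L.$$
By Proposition 9, $L^dp(t)\to e^s$, and $L^dp(t-K)=O(1)$ for every fixed $K$.

We need two comparisons between cubes of different sizes. For fixed integers $R,\ell\ge1$ and large $L$,
$$p_R(t)\le C_R\,p(t-C)=O(L^{-d}),\qquad \ell^dp_{1/\ell}(t-1)\le2p(t-1).\tag{20}$$
The first follows from (4), with a partition subordinate to cubes of side one. The second follows from $1-p\le(1-p_{1/\ell})^{\ell^d}$, which holds by independence and domain monotonicity.

### Step 1. Independent unit cubes

Order the unit lattice cubes in $\Lambda_L$ as $Z_1,Z_2,\dots$, so that $\mu_n=\lambda_1(Z_n)$ increases. Let $x_n$ be the centre of $Z_n$.

There are $(1+o(1))L^d$ such cubes, and their ground state energies are independent and identically distributed. Moreover $L^dp(a_L-sb_L)\to e^s$ for every $s$. By the Poisson limit theorem, $\big((\mu_n+a_L)/b_L,\ x_n/L\big)_n$ has the limit described in Theorem 2(a).

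### Step 2. Deep wells lie in unit cubes

Fix an integer $R\ge1$ and $\eta\in(0,1)$. We claim that, whp, every lattice cube $D$ of side $R$ that meets $\Lambda_L$ satisfies the following.

1. $\lambda_2(D)\ge-t$.
2. If $\lambda_1(D)<-t$, then $D\subset\Lambda_L$ and $\Delta_t(D)\le\eta$.
3. If $\lambda_1(D)<-t$, then $D$ contains a unit lattice cube $Z$ with $\lambda_1(Z)\le\lambda_1(D)+\eta$.

There are $O(L^d)$ such cubes, and $O(L^{d-1})$ of them are not contained in $\Lambda_L$. Properties 1 and 2 follow by a union bound from (20) and Propositions 10 and 8.

For property 3, fix an integer $\ell$. Consider the small cubes of side $1/\ell$ with corners in $(3\ell)^{-1}\mathbb Z^d$. Suppose $\lambda_1(D)<-t$, and let $(z,\varphi)$ nearly attain the infimum in $\Delta_t(D)$. Some small cube $D'$ contains $z$ at distance at least $1/(3\ell)$ from its boundary.

Take $\theta\in C_c^\infty(D')$ equal to one on $B_{1/(6\ell)}(z)$, with $|\nabla\theta|\le C\ell$. By (3),
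$$\lambda_1(D')\le\lambda_1(D)+\|\varphi\nabla\theta\|^2/\|\theta\varphi\|^2.$$
Property 2 holds with an arbitrarily small tolerance. So, whp, the last term is at most $\eta$ for all these $D$ simultaneously.

If $D'$ lies in a unit lattice cube $Z$, then $Z\subset D$, because $z\in Z\cap D$. In that case property 3 holds.

Only $O(L^d\ell^{d-1})$ small cubes meeting $\Lambda_L$ fail to lie in a unit lattice cube. By (20), the probability that one of them has ground state energy below $-t+1$ is at most $C/\ell$, with $C$ independent of $\ell$. Since $\ell$ is arbitrary, property 3 holds whp.

### Step 3. Eigenvalues

We show that
$$\lambda_n(\Lambda_L)-\mu_n\to0\quad\text{in probability, for each }n.\tag{21}$$
The ground states of $Z_1,\dots,Z_n$ have disjoint supports, so the min–max principle gives $\lambda_n(\Lambda_L)\le\mu_n$.

For the lower bound, choose $s$ so large that $\mu_n<-t$ with probability close to one. Fix $R$ and $\eta$. For $i<n$, let $D^i$ be the lattice cube of side $10R+1$ concentric with $Z_i$. By Step 1, these cubes are disjoint whp. Work on these events and on the events of Step 2 for the sides $2R$ and $10R+1$.

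Choose $\vartheta:\mathbb R^d\to[0,\pi/2]$ with $|\nabla\vartheta|\le C/R$. We require $\vartheta=\pi/2$ within sup-distance $3R$ of $\bigcup_{i<n}Z_i$, and $\vartheta=0$ beyond sup-distance $4R$. The functions
$$\theta^i=1_{D^i}\sin\vartheta\quad(i<n),\qquad\hat\theta_k=\theta_k(\cdot/R)\cos\vartheta\quad(k\in\mathbb Z^d)$$
have squares summing to one. Their squared gradients sum to at most $C/R^2$.

Let $u\in\mathcal D(\Lambda_L)$ be such that $\theta^iu$ is orthogonal to a fixed ground state of $D^i$, for each $i<n$. These are $n-1$ linear conditions. Property 1 gives
$$q(\theta^iu)\ge-t\|\theta^iu\|^2\ge\mu_n\|\theta^iu\|^2.$$

A nonzero $\hat\theta_ku$ is supported in a lattice cube of side $2R$ that contains none of $Z_1,\dots,Z_{n-1}$. By property 3, the ground state energy of that cube is at least $\mu_n-\eta$. Hence (4) gives
$$q(u)\ge\big(\mu_n-\eta-C/R^2\big)\|u\|^2.$$
By the min–max principle, $\lambda_n(\Lambda_L)\ge\mu_n-\eta-C/R^2$. This proves (21).

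### Step 4. Eigenfunctions in $L^2$

By property 2 with $R=1$, and since $t\sim a_L$, there are points $z_i\in Z_i$ and normalized ground states $f_i$ of $Z_i$ such that, in probability,
$$a_L^{-d/4}f_i(z_i+\cdot/\sqrt{a_L})\to\psi\ \text{ in }L^2,\qquad a_L^{-1}\xi(z_i+\cdot/\sqrt{a_L})\to-Q^2\ \text{ in }H^{-2}_{\rm loc}.\tag{22}$$

Write $\lambda_j=\lambda_j(\Lambda_L)$ and $w_j=\sum_{i\le n}\langle\varphi_{j,L},f_i\rangle^2$. Then $0\le w_j\le1$, $\ \sum_jw_j=n$ and $\sum_jw_j\lambda_j=\sum_{i\le n}\mu_i$. It follows that
$$(\lambda_{n+1}-\lambda_n)\sum_{j>n}w_j\le\sum_{i\le n}(\mu_i-\lambda_i).$$
The right side tends to zero by (21). By Step 1, (21) and the lower bound on $b_L$, the gap $\lambda_{n+1}-\lambda_n$ is bounded away from zero in probability. So $\sum_{j>n}w_j\to0$.

The quantity $2\sum_{j>n}w_j$ is the squared Hilbert–Schmidt distance between the projections onto the spans of $(\varphi_{j,L})_{j\le n}$ and $(f_i)_{i\le n}$. Using this for $n$ and $n-1$, and choosing the sign of $\varphi_{n,L}$, we get $\|\varphi_{n,L}-f_n\|\to0$. Therefore
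$$v_L:=a_L^{-d/4}\varphi_{n,L}(z_n+\cdot/\sqrt{a_L})\to\psi\quad\text{in }L^2,\text{ in probability}.\tag{23}$$

### Step 5. Uniform convergence and the maximum

By Lemma 2 and a union bound, the following holds whp. On every $D_k$ that meets $\Lambda_L$ we have $\xi=\omega+h$, where the triple of $\omega$ is bounded by $M$ and
$$\|h\|^2\le5d\log L\le Ca_L^\gamma.$$

Write $a=a_L$. By Lemma 1, the function $v(y)=a^{-d/4}(e^{-W}\varphi_{n,L})(y/\sqrt a)$ is a weak solution in $\sqrt a\,(D_k\cap\Lambda_L)$ of
$$-\operatorname{div}\big(e^{2W}\nabla v+a^{-1/2}Fv\big)+a^{-1/2}F\cdot\nabla v+a^{-1}\big(F_0+e^{2W}(h-\lambda_n)\big)v=0.$$
The coefficients are evaluated at $y/\sqrt a$, and $v$ vanishes on $\sqrt a\,(D_k\cap\partial\Lambda_L)$.

Uniformly in $k$ and $L$, the equation is elliptic, its first-order coefficients are bounded, and $\|v\|\le e^M$. Its zeroth-order coefficient is bounded in $L^2$ on unit balls, because $\|h\|^2\le Ca^\gamma$ and $|\lambda_n|\le2a$ whp.

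Since $2>d/2$, the De Giorgi–Nash–Moser estimates apply, both in the interior and up to the Dirichlet boundary of a cube [LU, Chapter 3, §§13–14]. They bound a Hölder norm of $v$ on $\sqrt a\,(k+[-\frac34,\frac34]^d)$ by a constant. As $W$ is bounded in $\mathcal C^{\alpha_0}$, the function $v_L$ is, whp, bounded in a fixed Hölder space on all of $\mathbb R^d$.

Together with (23), this gives $\|v_L-\psi\|_\infty\to0$ in probability. The function $\psi$ is strictly radially decreasing, so
$$\sqrt{a_L}\,(U_{n,L}-z_n)\to0\quad\text{in probability}.$$
We may therefore replace $z_n$ by $U_{n,L}$ in the limit of $v_L$ and in the limit of the noise in (22). This proves (b).

Finally, $(U_{n,L}-x_n)/L\to0$ in probability. Step 1 and (21) now give (a). $\square$
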